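\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm,framed,enumerate}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}

\newcommand{\E}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\idx}{\mathtt{idx}}
\newcommand{\ALG}{\mathtt{ALG}}
\newcommand{\GR}{\mathtt{GR}}

\title{Derandomizing Online Bipartite Matching with Random Arrivals}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
In online bipartite matching with random arrivals, the vertices on one side of an unknown graph appear in a uniformly random order, and each must be served on the spot. Randomized algorithms reach the competitive ratio $0.698$. For deterministic algorithms, the best known ratio has been $1-1/e$ since the work of Goel and Mehta (2008), and it has been open whether this ratio is optimal.

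We show that it is not, and that randomization gives no asymptotic advantage in this model. For every $\gamma$-competitive randomized algorithm and every $\eps>0$, some deterministic algorithm is $(\gamma-\eps)$-competitive up to an additive constant. We also give a deterministic polynomial-time algorithm with asymptotic ratio $0.698$. Both results come from a scheme called \emph{sample-shuffle matching (SSM)}, which resembles the shuffle technique of Zhang \textit{et al.} for online cost sharing. SSM either maps the order of past arrivals bijectively to a seed, or places new arrivals in an image ordering and serves them according to their marginal contributions there. Finally, we remove the additive constant and obtain a deterministic polynomial-time algorithm with ratio $1-1/e+\delta$ on every instance, for an absolute constant $\delta>0$.
\end{abstract}

\section{Introduction}

In online bipartite matching, one side of a graph is present from the start and the vertices of the other side arrive one at a time. Each arriving vertex reveals its neighbors and can be matched to a free one only at that moment. If an adversary chooses the arrival order, randomization is essential. Deterministic algorithms cannot guarantee more than half of the maximum matching, while the randomized algorithm Ranking guarantees $1-1/e$, which is optimal~\cite{KVV}.

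In many applications the order is not adversarial. For example, a platform that assigns requests to providers may face an arbitrary collection of requests whose order is a matter of chance. The platform may also want every assignment to be determined by the public record of requests, so that anyone can audit it without trusting a private lottery. It then needs a deterministic algorithm for the \emph{random-order model}.

Goel and Mehta~\cite{GM} proved that the greedy algorithm with a fixed priority order has ratio $1-1/e$ in this model, and that no deterministic algorithm exceeds $3/4$ on all instances. The ratio of randomized algorithms has since risen to $0.653$~\cite{KMT}, $0.696$~\cite{MY} and $0.698$~\cite{PT}. To our knowledge, the deterministic ratio has not moved (see, e.g., the overview in~\cite{BEM}). Pena and Borodin~\cite{PB} state as open whether the greedy algorithm is optimal among deterministic algorithms. More broadly, Borodin, Karavasilis and Zhang~\cite{BKZ} ask whether deterministic random-order algorithms can simulate randomized ones with little or no loss.

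We answer the first question negatively, and the second positively for bipartite matching. Using the arrival order in place of coins is also suggested by the work of Zhang \textit{et al.}~\cite{shuffle} on incentives for early arrival in cost sharing. They map the arrival order to an \emph{image ordering} by a bijection that is computed online, and charge each player her marginal cost in the image. Since a bijection preserves the uniform distribution, their deterministic mechanism has the same expected payments as a lottery over orderings.

Our algorithm has parallels to both parts of this idea. First, an online bijection turns the order of a sample of arrivals into a seed for a randomized algorithm. This is not enough, because many vertices may have the same neighborhood, and then the sample has too few distinguishable orders. In that case the sample predicts the rest of the input. We build an image ordering from it, and match a newcomer exactly when its marginal contribution in the image is one. The resulting algorithm needs neither the number of arrivals, nor the set of offline vertices, nor names for the online vertices.

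Our results are the following.
\begin{itemize}
\item Every randomized algorithm can be made deterministic with an arbitrarily small loss in its asymptotic ratio (Theorem~\ref{thm:blackbox}). Hence the optimal asymptotic ratios of deterministic and randomized algorithms are equal.
\item There is a deterministic polynomial-time algorithm with asymptotic ratio $0.698$ (Theorem~\ref{thm:poly}). This agrees, to three decimals, with the best randomized guarantee we know of.
\item There is a deterministic polynomial-time algorithm with ratio $1-1/e+\delta$ on all instances, without any additive term (Theorem~\ref{thm:strict}).
\end{itemize}
The additive constants in the first two results are very large, and $\delta$ is very small. The last two results use the computer-assisted theorem of~\cite{PT}, which we state in Section~\ref{sec:poly}.

Section~\ref{sec:model} sets up the model. Section~\ref{sec:large} presents SSM and analyzes it for an abstract source of seeded algorithms. Section~\ref{sec:rules} constructs two such sources, and Section~\ref{sec:general} removes the additive constant.

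\subsection{Other Related Work}

Drawing random bits from the input order is not a new idea. The closest work is~\cite{BKZ}, which extracts one biased bit in order to simulate one-bit algorithms for knapsack and scheduling, at a constant-factor loss. Pena and Borodin~\cite{PB} use the order implicitly to show that disjoint copies of a $2\times2$ graph give no asymptotic hardness for matching. Braverman \textit{et al.}~\cite{BVWY} take a seed from a prefix of a random-order stream to estimate frequency moments. Karisani \textit{et al.}~\cite{KDBHM} derandomize secretary algorithms using continuous arrival times, which our model does not provide.

Several of our tools are known. The particular bijection in Section~\ref{sec:index} is enumerative coding~\cite{Cover}, the basis of the extractor of Elias~\cite{Elias}. Replacing a randomized algorithm by a short list of deterministic ones is Newman's argument~\cite{Newman}, which was used for online algorithms in~\cite{BKKK} and for matching in~\cite{DKR}. The latter paper also studies Ranking with few rank classes under adversarial arrivals. Following a matching that was computed on predicted arrivals goes back to~\cite{FMMM}; see also~\cite{CGLB}. A geometric schedule with a random offset is the usual device for an unknown horizon.

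On the negative side, no randomized algorithm has ratio above $1-e^{1-e}\approx0.8206$~\cite{CGPV}. We do not determine the optimal asymptotic ratio. We show that its value does not depend on access to coins.

\section{The Model}\label{sec:model}

Offline vertices are positive integers. The \emph{type} of an online vertex is its finite set of neighbors, and an \emph{instance} $G$ is a finite multiset of types. The members of $G$ arrive in a uniformly random order. An algorithm sees the type of each arrival, and either matches it irrevocably to a free neighbor or discards it. We use the following notation for a multiset $S$ in which type $X$ has multiplicity $s_X$.
\begin{itemize}
\item $|S|$ is the number of members of $S$, and $\nu(S)$ is the size of a maximum matching of $S$.
\item A \emph{word} of $S$ is a sequence of types whose multiset is $S$. There are $W(S)=|S|!/\prod_X s_X!$ words, and a uniformly random order of $S$ produces a uniformly random word.
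\item The \emph{spread} of $S$ is $\ell(S)=|S|-\max_X s_X$. Adding a member to $S$ raises the spread by $0$ or $1$.
\end{itemize}

\begin{definition}
An algorithm is \textbf{asymptotically $\gamma$-competitive} if there is a constant $C$ such that its expected matching size on every instance $G$ is at least $\gamma\nu(G)-C$. It is \textbf{$\gamma$-competitive} if this holds with $C=0$.
\end{definition}

Our deterministic algorithms receive no advance information. The randomized algorithms that we simulate may be told a set $[N]=\{1,\dots,N\}$ containing all offline vertices.

\begin{definition}
\textbf{Greedy} matches each arrival to its smallest free neighbor, if there is one. We write $\GR$ for the size of its matching.
\end{definition}

To \emph{scan} the edges in some order is to go through them and accept each edge whose endpoints are both free. An edge is accepted exactly when no earlier edge sharing an endpoint is accepted. So the outcome depends only on the relative order of edges that share an endpoint. In particular, Greedy's matching is also produced by the \emph{offline view}, in which the offline vertices take turns in increasing order and each picks its earliest free neighbor. The following fact is standard.

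\begin{proposition}\label{prop:delete}
For a fixed arrival order, deleting one vertex, online or offline, lowers $\GR$ by $0$ or $1$.
\end{proposition}
\begin{proof}
Delete an online vertex, and let $F$ and $F'$ be the sets of free offline vertices in the original run and in the new run. We claim that $F\subseteq F'$ and $|F'\setminus F|\le1$ at all times. This holds up to and including the turn of the deleted vertex. If a later arrival picks the extra vertex of $F'$ in the new run, then its choice in the original run, if any, becomes the extra vertex. Otherwise it behaves identically in both runs. This proves the claim. For an offline vertex, apply the same argument to the offline view.
\end{proof}

We also use one probabilistic estimate repeatedly. Let $N'$ count the members of a fixed set of online vertices that are among the first $t$ arrivals, and let $\mu=\E N'>0$. Since $N'$ is hypergeometric, Chebyshev's inequality gives
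\begin{equation}\label{eq:cheb}
\operatorname{Var}N'\le\mu\qquad\text{and}\qquad\Pr[N'<\mu/2]\le4/\mu .
\end{equation}

\section{Instances with a Large Optimum}\label{sec:large}

Throughout this section, we fix an integer $B\ge10$ and put
\[
\eps=1/B,\qquad R=B^B .
\]
Section~\ref{sec:index} turns orders into seeds, Section~\ref{sec:ssm} defines SSM, and Section~\ref{sec:proofs} proves its guarantee.

\subsection{Shuffle-Based Matching Algorithms}\label{sec:index}

Order the types lexicographically. We number the words of each multiset by a rule that is updated at every arrival.

\begin{definition}[Index]
The empty word has index $0$. If the word $wX$, consisting of $w$ followed by $X$, has multiset $S$, then
\[
\idx(wX)=\idx(w)+\sum_{Y<X}W(S-Y),
\]
where the sum is over the distinct types $Y<X$ of $S$, and $S-Y$ is $S$ with one copy of $Y$ removed.
\end{definition}

As with the shuffle rule of~\cite{shuffle}, we invert this map by identifying the last arrival.

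\begin{proposition}\label{prop:index}
For every $S$, the map $\idx$ is a bijection from the words of $S$ to $\{0,\dots,W(S)-1\}$.
\end{proposition}
\begin{proof}
We use induction on $|S|$. For nonempty $S$ we have $W(S)=\sum_Y W(S-Y)$. So the range splits into consecutive blocks, one of length $W(S-Y)$ for each type $Y$. The block containing an index determines the last arrival. By induction, the position inside the block determines the rest of the word.
\end{proof}

\begin{proposition}\label{prop:count}
If a nonempty multiset $S$ has $t$ members and $d$ distinct types, then
\[
W(S)\ge2^{\ell(S)}\qquad\text{and}\qquad W(S)\ge t!/(t-d+1)!\ge d!\,.
\]
\end{proposition}
\begin{proof}
Start with the $a$ copies of a most frequent type and add the other members one by one. Adding the $c$-th copy of a type multiplies $W$ by at least $(a+c)/c\ge2$. This gives the first bound. For the second, the inequality $a!\,b!\le(a+b-1)!$ for $a,b\ge1$ gives $\prod_X s_X!\le(t-d+1)!$, and $t\ge d$.
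\end{proof}

Given the multiset $S$ of the first $t$ arrivals, their index is uniform and independent of the order of the later arrivals. It can therefore select an algorithm from a list of length $W(S)$. The next definition states what we need from these lists.

\begin{definition}[Seeded Rule]\label{def:rule}
Let $0<\gamma\le1$. A \textbf{$\gamma$-seeded rule} declares some multisets \textbf{rich}, and assigns to each rich $S$ a list of $W(S)$ deterministic online algorithms, so that the following hold.
\begin{enumerate}[(a)]
\item There is a constant $C_0\ge0$ with this property. If $S$ is rich and $H$ is an instance with $|H|\le R|S|$ and $\nu(H)\le2R\,\nu(S)$, then a uniformly random algorithm from the list of $S$ has expected matching size at least $(\gamma-2\eps)\nu(H)-C_0$ on $H$.
\item For every $\beta>0$ and all sufficiently large $k$, every $S$ with $\nu(S)\le k$ and at least $\beta k$ distinct types is rich.
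\end{enumerate}
\end{definition}

We construct seeded rules in Section~\ref{sec:rules}. For now, we fix one.

\subsection{The Sample-Shuffle Matching Algorithm}\label{sec:ssm}

The building block of SSM is a \emph{planner}. A planner watches a sample and then proposes pairwise distinct offline neighbors to some of the later arrivals. It ignores the actual matching. Its \emph{value} is the number of proposals it makes.

\begin{framed}
\noindent The \textbf{planner with sample size $t$} reads the word $w$ of the first $t$ arrivals of its stream. Let $S$ be the multiset of $w$. It serves arrivals $t+1,\dots,Rt$ as follows.
\begin{itemize}
\item \textbf{Case 1 (seed).} If $S$ is rich, it runs algorithm number $\idx(w)$ from the list of $S$ on these arrivals, with all offline vertices initially free. It proposes the partners chosen by this run.
\item \textbf{Case 2 (replay).} Otherwise, it forms an \emph{image ordering} by writing $w$ out $R$ times. The $Rt$ positions are called \emph{slots}. A slot is \emph{marginal} if adding it to the slots before it increases $\nu$. The planner fixes a matching that covers the marginal slots. The $i$-th arrival of type $X$ after the sample is placed in the $i$-th slot of type $X$. If this slot exists and is marginal, the planner proposes the partner of the slot.
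\end{itemize}
\end{framed}

The matching in Case 2 exists because the sets of slots that can be matched form a matroid with rank function $\nu$, and the marginal slots are its greedy basis. We compute it by a fixed augmenting-path procedure.

\begin{example}
Let $X=\{1,2\}$ and $Y=\{1\}$, and suppose that the sample $w=XY$ is not rich. The image ordering is $XYXY\cdots$, and only its first two slots are marginal. Their partners are $2$ and $1$. So the next arrival of type $X$ is offered $2$, whether it comes before or after the next arrival of type $Y$.
\end{example}

A planner is useful when its sample is a small fraction of the stream, but not too small. Since the length of the stream is unknown, SSM starts new planners on a geometric schedule. It reads the offset of the schedule from the index of a short opening segment. SSM also has an integer parameter $P\ge1$, which makes it leave Greedy only with probability about $1/P$. We use $P=1$ until Section~\ref{sec:general}. Put
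\[
L=\lceil\log_2(B^2P)\rceil .
\]

\begin{framed}
\noindent\textbf{Sample-shuffle matching (SSM).}
\begin{itemize}
\item \textbf{Opening.} Run Greedy up to and including the first time $\tau$ at which the arrivals so far have spread $L+1$. Let $I$ be the index of the first $\tau-1$ arrivals, and let $W$ be the number of words of their multiset.
\item If $I\ge B\lfloor W/(BP)\rfloor$, continue with Greedy forever. Otherwise become \emph{active}, and put $j=I\bmod B$.
\item \textbf{Active part.} Regard the arrivals after time $\tau$ as a new stream, numbered $1,2,\dots$. On this stream, run one planner for each sample size
\[
t\in\{B^j,\ B^jR,\ B^jR^2,\dots\}.
\]
The planner with sample size $t$ is in charge of arrivals $t+1,\dots,Rt$. If an arrival is proposed a vertex that is actually free, match the two. Otherwise match the arrival to its smallest free neighbor, if there is one.
\end{itemize}
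\end{framed}

SSM is deterministic. We write $\ALG$ for the size of its matching, and set $\tau=\infty$ if the opening never ends.

\begin{theorem}\label{thm:main}
Fix $B$ and a $\gamma$-seeded rule. There is a constant $C\ge1$, independent of $P$, such that every instance $G$ with $\nu(G)=k$ satisfies at least one of the following.
\begin{enumerate}[(i)]
\item $\ALG\ge(1-\eps)k$ in every arrival order.
\item $\displaystyle\E[\ALG]\ge\Big(1-\frac1P\Big)\E[\GR]+\frac{(\gamma-12\eps)k-CL}{P}$.
\end{enumerate}
\end{theorem}

\begin{corollary}\label{cor:asym}
With $P=1$, SSM is asymptotically $(\gamma-12\eps)$-competitive.
\end{corollary}

\subsection{Proofs of Properties of SSM}\label{sec:proofs}

We first analyze a single planner, then the schedule, and then the opening.

\subsubsection{A single planner}

Suppose the planner's stream is a random order of an instance $G$ with $|G|=n$ and $\nu(G)=k$, and suppose that
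\begin{equation}\label{eq:scale}
n/R\le t\le\eps n .
\end{equation}
Let $S$ be the multiset of the sample, and let $H$ be the rest of $G$. For each type $X$ of $G$, let $n_X$ and $s_X$ be its multiplicities in $G$ and in $S$. Define
\[
\mu_X=\E[s_X]=n_Xt/n,\qquad Z_X=\big(|s_X-\mu_X|-\eps\mu_X\big)^+,\qquad Z=\sum_X Z_X .
\]
For $b>0$ we have $(a-b)^+\le a^2/(4b)$. Hence \eqref{eq:cheb} gives
\begin{equation}\label{eq:Z}
\E[Z_X]\le\frac{\operatorname{Var}s_X}{4\eps\mu_X}\le\frac B4 .
\end{equation}

\begin{lemma}\label{lem:replay}
In Case 2, the value of the planner is at least $(1-5\eps)k-3RZ$.
\end{lemma}
\begin{proof}
Let $b_X$ be the number of marginal slots of type $X$. Since $\nu$ is submodular, once a slot of type $X$ is not marginal, no later slot of that type is marginal. So the marginal slots of type $X$ are the first $b_X$ slots of that type. With $y_X=n_X-s_X$, the value of the planner is therefore $\sum_X\min(y_X,b_X)$.

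Let $r=\lfloor n/t\rfloor\le R$, and let $\widehat G$ be the multiset of the first $rt$ slots. It contains $x_X=rs_X$ copies of $X$. Counting the marginal slots among these gives
\[
\nu(\widehat G)=\sum_X\min(x_X,b_X).
\]
By \eqref{eq:scale}, we have $\mu_X\le\eps n_X$ and $(1-\eps)n_X\le r\mu_X\le n_X$. Together with $|s_X-\mu_X|\le\eps\mu_X+Z_X$, this yields
\[
(1-2\eps)n_X-RZ_X\le x_X\le(1+\eps)n_X+RZ_X,\qquad y_X\ge(1-2\eps)n_X-Z_X .
\]
Suppose a maximum matching of $G$ uses $m_X\le n_X$ vertices of type $X$. The lower bound on $x_X$ gives
\[
\nu(\widehat G)\ge\sum_X\min(m_X,x_X)\ge(1-2\eps)k-RZ .
\]
The upper bound on $x_X$ gives $n_X\ge(1-\eps)x_X-RZ_X$, and so $y_X\ge(1-3\eps)x_X-(R+1)Z_X$. Consequently,
\[
\sum_X\min(y_X,b_X)\ge(1-3\eps)\nu(\widehat G)-(R+1)Z\ge(1-5\eps)k-3RZ.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem:planner}
There is a constant $C_1\ge R$, depending only on $B$ and the seeded rule, such that under \eqref{eq:scale} the expected value of the planner is at least $(\gamma-8\eps)k-C_1$.
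\end{lemma}
\begin{proof}
By the choice of $C_1$, we may assume that $k$ is sufficiently large. Fix a maximum matching of $G$. The expected number of its online endpoints in the sample is $kt/n$, which lies in $[k/R,\eps k]$. Hence $\E[\nu(H)]\ge(1-\eps)k$. Moreover, by \eqref{eq:cheb}, the event $\mathcal B=\{\nu(S)<k/(2R)\}$ has probability at most $4R/k\le\eps$.

Let $V(S)\ge0$ be the expected value of the planner given $S$. Given $S$, the index of the sample is uniform by Proposition~\ref{prop:index}, and the order of $H$ is uniform and independent of it. If $S$ is rich and $\mathcal B$ does not occur, then Definition~\ref{def:rule}(a) applies, so $V(S)\ge\gamma\nu(H)-2\eps k-C_0$. If $S$ is not rich, then Lemma~\ref{lem:replay} applies. Since $\gamma\nu(H)\le k$, in all cases
\[
V(S)\ge\gamma\nu(H)-5\eps k-C_0-k\cdot\mathbf 1[\mathcal B]-\min(3RZ,k)\cdot\mathbf 1[S\text{ is not rich}].
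\]
We claim that the last term has expectation at most $\eps k$. Let $D$ be the number of distinct types of $G$, and let $\eta=1/(RB^2)$.
\begin{itemize}
\item \textbf{Case 1: $D\le\eta k$.} By \eqref{eq:Z}, $\E[3RZ]\le RBD\le\eps k$.
\item \textbf{Case 2: $D>\eta k$.} Choose one vertex of each type. By \eqref{eq:cheb}, the sample contains at least $D/(2R)\ge\eta k/(2R)$ of these vertices, except with probability $4R/(\eta k)\le\eps$. When it does, $S$ is rich by Definition~\ref{def:rule}(b).
\end{itemize}
This proves the claim. Taking expectations gives $\E[V(S)]\ge\gamma(1-\eps)k-7\eps k-C_0\ge(\gamma-8\eps)k-C_0$.
\end{proof}

\subsubsection{The schedule}

If $\tau<\infty$, let $S_0$ be the multiset of the first $\tau-1$ arrivals, and let $G'$ be the multiset of the arrivals after time $\tau$. Let $\mathcal H$ record $S_0$ and the type of arrival $\tau$. It determines $\tau$ and $G'$. If $\tau=\infty$, let $\mathcal H$ record only this fact, and let $G'$ be empty.

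\begin{lemma}\label{lem:opening}
Condition on a value of $\mathcal H$ with $\tau<\infty$. Then the word of $S_0$ and the word of $G'$ are uniform and independent. SSM becomes active with a probability $q\in[(1-\eps)/P,\ 1/P]$. Given that it is active, $j$ is uniform on $\{0,\dots,B-1\}$ and independent of the word of $G'$.
\end{lemma}
\begin{proof}
We have $\ell(S_0)=L$, and every sub-multiset of $S_0$ has spread at most $L$. So rearranging the first $\tau-1$ arrivals, or the arrivals after time $\tau$, does not change $\mathcal H$. This gives the first statement. By Proposition~\ref{prop:index}, $I$ is then uniform on $\{0,\dots,W-1\}$. By Proposition~\ref{prop:count}, $W\ge2^L\ge B^2P$. Hence $q=B\lfloor W/(BP)\rfloor/W$ lies between $1/P-B/W\ge(1-\eps)/P$ and $1/P$. Finally, the active indices form an interval whose length is a multiple of $B$.
\end{proof}

\begin{lemma}\label{lem:active}
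If $\tau<\infty$, then $\E[\ALG\mid\mathcal H,\text{ active}]\ge(\gamma-9\eps)\nu(G')-C_1$.
\end{lemma}
\begin{proof}
Every proposed vertex ends up matched, because it is either taken when proposed or was taken earlier. The proposals of one planner are distinct. So $\ALG$ is at least the value of any single planner.

Let $n'=|G'|$. If $n'\le R$, the claim is trivial. Otherwise define $a\ge B$ by $B^a<n'\le B^{a+1}$. With probability $1-\eps$ we have $j\not\equiv a\pmod B$. For such $j$, the schedule contains a sample size $t=B^b$ with $a-B<b<a$, and this size satisfies $n'/R\le t\le\eps n'$. The order of $G'$ is uniform given $j$, so Lemma~\ref{lem:planner} applies to this planner. The remaining value of $j$ costs at most a further $\eps\nu(G')$.
\end{proof}

\subsubsection{The opening}

The opening can be long only if almost all vertices have the same type, and such instances are easy.

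\begin{lemma}\label{lem:dichotomy}
Let $\nu(G)=k$. If $\ell(G)\le\eps k$, then $\ALG\ge(1-\eps)k$ in every order. If $\ell(G)>\eps k$, then $\E[\nu(G')]\ge(1-2\eps)k-48B^3L$.
\end{lemma}
\begin{proof}
Let $n=|G|$, and let $X$ be a most frequent type, with multiplicity $n_X$. Then $k\le\ell(G)+\min(n_X,|X|)$. SSM never discards an arrival that has a free neighbor. So it matches either all copies of $X$ or all offline vertices in $X$. Hence $\ALG\ge k-\ell(G)$, which proves the first statement.

For the second, we may assume $k\ge48B^3L$. Split the types into two groups, each with at least $\ell(G)/3$ vertices. If $n_X\ge n/3$, take $X$ alone as one group. Otherwise, add types to the first group until it has at least $n/3$ vertices; it then has fewer than $2n/3$.

Consider the first $\lfloor\eps n\rfloor\ge\eps n/2$ arrivals. The expected number of them in each group is at least $\eps^2k/6\ge8BL$. By \eqref{eq:cheb}, with probability at least $1-\eps$, both groups contribute at least $4BL\ge L+1$ of these arrivals. In that event their spread is at least $L+1$, so $\tau\le\lfloor\eps n\rfloor$. The vertices after position $\lfloor\eps n\rfloor$ have expected maximum matching size at least $(1-\eps)k$. Therefore $\E[\nu(G')]\ge(1-\eps)k-\eps k$.
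\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Lemma~\ref{lem:dichotomy}, we may assume $\ell(G)>\eps k$. Condition on a value of $\mathcal H$ with $\tau<\infty$, and let $g=\E[\GR\mid\mathcal H]$.

Fix the word of $G'$, and compare two words of $S_0$. They become identical once we delete the $L$ vertices outside a fixed most frequent type of $S_0$. By Proposition~\ref{prop:delete}, their values of $\GR$ differ by at most $L$. With Lemma~\ref{lem:opening}, this gives
\[
\E[\GR\mid\mathcal H,\text{ active}]\le g+L .
\]
When SSM is not active, $\ALG=\GR$. Hence, by Lemmas~\ref{lem:opening} and~\ref{lem:active},
\begin{align*}
\E[\ALG\mid\mathcal H]
&=g+q\,\E[\ALG-\GR\mid\mathcal H,\text{ active}]\\
&\ge\Big(1-\frac1P\Big)g+\frac{1-\eps}{P}\,\E[\ALG\mid\mathcal H,\text{ active}]-\frac LP\\
&\ge\Big(1-\frac1P\Big)g+\frac{\gamma\nu(G')-10\eps k-C_1-L}{P}.
\end{align*}
The final bound also holds when $\tau=\infty$, since then $\ALG=\GR$ and $\nu(G')=0$. Taking expectations and applying Lemma~\ref{lem:dichotomy} gives (ii) with $C=C_1+1+48B^3$.
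\end{proof}

\section{Two Classes of Seeded Rules}\label{sec:rules}

We now supply the lists of Definition~\ref{def:rule}. The first construction applies to every randomized algorithm. The second is specific to Ranking and runs in polynomial time.

\subsection{Arbitrary Randomized Algorithms}

\begin{theorem}\label{thm:blackbox}
If some randomized algorithm is asymptotically $\gamma$-competitive, then for every $\gamma'<\gamma$ some deterministic algorithm is asymptotically $\gamma'$-competitive.
\end{theorem}
\begin{proof}
Let $\mathcal A$ have expected matching size at least $\gamma\nu-C_0$ on every instance. By Corollary~\ref{cor:asym}, it suffices to construct a $\gamma$-seeded rule for every $B$. For a sample $S$ of size $t$, put $m=Rt$, and declare $S$ rich if $W(S)\ge B^2m^3$.

\emph{Condition (b).} If $S$ has at least $\max(5,\beta k)$ distinct types, then $t\ge\beta k$. Proposition~\ref{prop:count} gives $W(S)\ge t(t-1)(t-2)(t-3)$, which exceeds $B^2R^3t^3$ when $k$ is large.

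\emph{Reduction to finitely many inputs.} Let $|H|\le m$. Truncate each arriving type to its $m$ smallest elements. This preserves $\nu(H)$. Indeed, a vertex that is matched to a discarded neighbor retains $m$ neighbors, of which at most $m-1$ are used by other vertices. At most $m^2$ offline vertices remain. Rename them $1,2,\dots$ in order of first appearance, listing the new vertices of one arrival in increasing order. Both steps can be done online. The result is a sequence $z$ of at most $m$ subsets of $[m^2]$, and there are at most $(2^{m^2}+1)^m\le2^{2m^3}$ such sequences.

The new names depend on the arrival order, so we symmetrize $\mathcal A$. Let $\mathcal A^*$ apply a uniformly random permutation to $[m^2]$, run $\mathcal A$, and translate its answers back. Let $a(z)$ be the expected matching size of $\mathcal A^*$ on $z$. Then $a(z)$ is invariant under permutations of $[m^2]$. It therefore has the same value as under a renaming that is fixed in advance. Averaging over the orders of $H$ gives
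\begin{equation}\label{eq:sym}
\E[a(z)]\ge\gamma\nu(H)-C_0 .
\end{equation}

\emph{Condition (a).} Draw the coins of $\mathcal A^*$ independently $W(S)$ times, obtaining $W(S)$ deterministic algorithms. On a fixed $z$, their matching sizes are independent, lie in $[0,\nu(z)]$, and have mean $a(z)$. By Hoeffding's inequality, their average is below $a(z)-\eps\nu(z)$ with probability at most $\exp(-2\eps^2W(S))\le e^{-2m^3}$. Since $2^{2m^3}e^{-2m^3}<1$, some outcome has average at least $a(z)-\eps\nu(z)$ for all $z$ at once. Take this outcome, preceded by truncation and renaming, as the list of $S$. By \eqref{eq:sym}, condition (a) holds.
\end{proof}

The same proof applies if both algorithms are told the number of arrivals. The planner then passes $|H|$ to $\mathcal A$, and each sequence $z$ is evaluated with its own length.

\subsection{A Polynomial-Time Rule}\label{sec:poly}

Let $K=240$. \emph{Class Ranking} gives each offline vertex $v$ an independent uniform class $c(v)\in[K]$. It matches each arrival to the free neighbor $v$ with the lexicographically smallest pair $(c(v),v)$. Its guarantee follows from the unit-weight case of a theorem of Peng and Tang.

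\begin{theorem}[{\cite[Theorem 1.1, with Sections 2.4 and 6]{PT}}]\label{thm:PT}
There is a nonincreasing function $h:[0,1)\to\mathbb R_{>0}$, constant on each interval $[\frac{i-1}{240},\frac i{240})$, with the following property. Give every vertex $z$ of a bipartite graph $G$ an independent uniform rank $x_z\in[0,1)$. Scan the edges $uv$ in decreasing order of the priority
\[
\frac{h(x_u)h(x_v)}{h(x_u)+h(x_v)},
\]
breaking ties admissibly. Then the expected matching size is at least $0.698015\,\nu(G)$.
\end{theorem}

Here tie-breaking is \emph{admissible} if the scan order is a measurable function of the ranks and lowering the rank of a vertex $z$ has the following two properties. It preserves the relative order of the pairs not containing $z$, and it moves no pair containing $z$ later relative to a pair not containing $z$.

\begin{lemma}\label{lem:class}
Class Ranking is $0.698015$-competitive.
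\end{lemma}
\begin{proof}
Let the online vertices $u$ arrive in increasing order of $x_u$, and put $c(v)=\lfloor Kx_v\rfloor+1$ for offline $v$. Break ties in priority by the smaller key $(x_u,u,c(v),v)$, compared lexicographically, where the online vertices are numbered arbitrarily. Lowering a rank weakly raises the priorities and weakly lowers the keys of the incident pairs, and it changes nothing else. So this rule is admissible.

The edges at an online vertex are scanned in order of $(c(v),v)$. The edges at an offline vertex are scanned in order of arrival. Class Ranking is a scan with the same order at every vertex, so it produces the same matching.
\end{proof}

An instance may have far more offline vertices than the seed has bits. We therefore reveal the classes only as far as needed. Let $Q=K!$.

\begin{framed}
\noindent\textbf{Lazy Class Ranking} reads a tape of digits in $\{0,\dots,Q-1\}$. Each offline vertex has a level $\lambda(v)$, initially $1$. For each arrival and for $c=1,\dots,K$, it \emph{tests} the free neighbors $v$ with $\lambda(v)=c$ in increasing order. A test reads one new digit.
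\begin{itemize}
\item If the digit is divisible by $K-c+1$, match the arrival to $v$ and go on to the next arrival.
\item Otherwise, set $\lambda(v)=c+1$.
\end{itemize}
If the tape runs out, make no further matches.
\end{framed}

\begin{lemma}\label{lem:lazy}
With an unlimited tape of independent uniform digits, Lazy Class Ranking has the same output distribution as Class Ranking. On an instance $H$, it reads at most $K\nu(H)$ digits in expectation.
\end{lemma}
\begin{proof}
Interpret a test as the question whether $c(v)=c$. Given all earlier answers, the classes of the free vertices are independent, and $c(v)$ is uniform on $\{\lambda(v),\dots,K\}$. So the answer is yes with probability $1/(K-c+1)$, as in the procedure. When round $c$ begins, all free neighbors have level at least $c$. Hence the first yes identifies the free neighbor with the smallest $(c(v),v)$. Each test succeeds with conditional probability at least $1/K$, and there are at most $\nu(H)$ successes. This gives the bound on the number of digits.
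\end{proof}

\begin{lemma}\label{lem:polyrule}
For every fixed $B$, there is a $0.698015$-seeded rule with which SSM runs in polynomial time for every fixed $P$.
\end{lemma}
\begin{proof}
For a sample $S$, put $T=2BKR\,\nu(S)$, and declare $S$ rich if $W(S)\ge BQ^T$. Algorithm number $i$ in the list of $S$ is Lazy Class Ranking, with the $T$ lowest base-$Q$ digits of $i$ as its tape.

\emph{Condition (a).} Let $0<\nu(H)\le2R\,\nu(S)$. By Lemma~\ref{lem:lazy} and Markov's inequality, a run with an unlimited uniform tape reads more than $T$ digits with probability at most $K\nu(H)/T\le\eps$. A uniform $i\in\{0,\dots,W(S)-1\}$ is smaller than $Q^T\lfloor W(S)/Q^T\rfloor$ with probability at least $1-\eps$, and given this event its $T$ lowest digits are uniform. So the run can be coupled to agree with Class Ranking except with probability $2\eps$. Lemma~\ref{lem:class} now gives (a) with $C_0=0$.

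\emph{Condition (b).} Suppose $\nu(S)\le k$ and $S$ has at least $\beta k$ distinct types. By Proposition~\ref{prop:count}, $W(S)\ge\lceil\beta k\rceil!$. For large $k$, this exceeds $BQ^{2BKRk}\ge BQ^T$.

\emph{Running time.} For a sample of size $t$, the numbers $W(S)$, $\idx(w)$ and $BQ^T$ have $O(t\log t)$ bits and are computable in polynomial time. A replay needs one incremental matching computation on $Rt$ slots, and $R$ is a constant. An arrival causes at most $K$ tests for each neighbor.
\end{proof}

Applying Corollary~\ref{cor:asym} with $B=10^6$ gives our second result.

\begin{theorem}\label{thm:poly}
There is a deterministic polynomial-time algorithm that is asymptotically $0.698$-competitive.
\end{theorem}

\section{Extension to General Instances}\label{sec:general}

An asymptotic guarantee says nothing about instances with a small optimum. On these instances we rely on Greedy, which beats $1-1/e$ by a margin that shrinks with the optimum. The next lemma keeps track of one term that the primal-dual analysis of~\cite{DJK} discards.

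\begin{lemma}\label{lem:greedy}
If $\nu(G)=k\ge1$, then $\displaystyle\E[\GR]\ge\Big(1-\frac1e\Big)k+\frac1{e\,k(k+1)}$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:delete}, we may delete all vertices outside a maximum matching $M$. Generate the order by giving each online vertex $u$ an independent uniform time $y_u\in[0,1]$, and use the offline view. When $u$ is matched, credit $e^{y_u-1}$ to $u$ and $1-e^{y_u-1}$ to its partner. The credits sum to $\GR$.

Fix $uv\in M$ and all times other than $y_u$. Let $\theta$ be the time of the partner of $v$ in the run without $u$, or $1$ if there is none. If $y_u<\theta$, then $u$ is matched. Indeed, if $u$ is still free at the turn of $v$, the two runs have agreed so far, and $v$ picks $u$. Next, by the invariant in the proof of Proposition~\ref{prop:delete}, every vertex that is free at the turn of $v$ in the run without $u$ is also free in the run with $u$. So $v$ always receives at least $1-e^{\theta-1}$. The expected credit of $u$ and $v$ together is thus at least
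\[
\int_0^\theta e^{y-1}\,dy+1-e^{\theta-1}=1-\frac1e .
\]

Now let $v$ be the smallest offline vertex. If $y_u<\theta$, then $v$ picks $u$, and its credit exceeds the bound used above by $e^{\theta-1}-e^{y_u-1}\ge(\theta-y_u)/e$. The expected excess is at least $\E[\theta^2]/(2e)$. Here $\theta$ is the minimum of $1$ and at most $k-1$ independent uniform times, so $\E[\theta^2]\ge2/(k(k+1))$. Summing over $M$ completes the proof.
\end{proof}

In Theorem~\ref{thm:main}, the additive loss $CL/P$ tends to zero almost linearly in $1/P$. On the other hand, it outweighs the gain only when $k=O(\log P)$. In this range, the margin of Greedy is much larger than the loss.

\begin{theorem}\label{thm:strict}
For some absolute constant $\delta>0$, there is a deterministic polynomial-time algorithm that is $(1-1/e+\delta)$-competitive.
\end{theorem}
\begin{proof}
Run SSM with the rule of Lemma~\ref{lem:polyrule} and $B=1500$, so that $\gamma-12\eps\ge0.69$. Let $C$ be the constant of Theorem~\ref{thm:main}, and put $k_0=40CL$. Since $L=O(\log P)$ and $C$ does not depend on $P$, we can fix $P\ge2$ with
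\[
P\ge24\,CL\,k_0^2 .
\]
Let $\nu(G)=k\ge1$, and write $\Delta=\E[\ALG]-(1-1/e)k$. If alternative (i) of Theorem~\ref{thm:main} holds, then $\Delta\ge k/20$. Otherwise alternative (ii) holds. Together with Lemma~\ref{lem:greedy} and $0.69-(1-1/e)>1/20$, it gives
\[
\Delta\ge\frac1{12k^2}+\frac{k/20-CL}{P}.
\]
\begin{itemize}
\item \textbf{Case 1: $k\ge k_0$.} Then $CL\le k/40$, so $\Delta\ge k/(40P)$.
\item \textbf{Case 2: $k<k_0$.} Then $\Delta\ge\frac1{12k_0^2}-\frac{CL}{P}\ge\frac1{24k_0^2}\ge\frac k{24k_0^3}$.
\end{itemize}
The theorem follows with $\delta=\min\{1/(40P),\ 1/(24k_0^3)\}$.
\end{proof}

Apart from the running time, this argument does not need Theorem~\ref{thm:PT}. It works equally with the seeded rule of Theorem~\ref{thm:blackbox}, applied to any randomized algorithm whose ratio exceeds $1-1/e$, such as Ranking~\cite{KMT,MY}.

\section{Discussion}

We have shown that Greedy is not the best deterministic algorithm for matching with random arrivals, and that deterministic and randomized algorithms have the same optimal asymptotic ratio. Any future improvement of the randomized ratio therefore carries over to deterministic algorithms, and any asymptotic hardness result for deterministic algorithms also applies to randomized ones. Our guarantees hold for i.i.d.\ arrivals from an unknown distribution as well, because such arrivals are in random order once their multiset is fixed.

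The contrast with adversarial arrivals has a simple source. An adversary who controls the order can present a complicated graph while supplying no randomness. An adversary who controls only the multiset can remove randomness only by repeating types, and repetition makes the graph easy to learn. The two cases of the planner exploit these two possibilities.

Some questions remain. Without an additive constant, the best deterministic ratio is now known to lie between $1-1/e+\delta$ and $3/4$, and we do not know whether it is below the randomized one. Our constants are far too large for practical use, so a simple deterministic rule that beats $1-1/e$ by a visible margin would be valuable. Finally, it would be interesting to extend the results to weighted matching, where a few arrivals can carry most of the optimum.

\end{document}
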